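\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\hA}{\widehat A}
\newcommand{\hB}{\widehat B}
\newcommand{\hE}{\widehat E}
\newcommand{\hL}{\widehat L}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Gal}{Gal}
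\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Commutative Johnson--Wilson spectra]{Ordinary Frobenius lifts and commutative Johnson--Wilson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every prime and every height, the Johnson--Wilson spectrum $E(n)$ has a form which is an $E_\infty$ ring spectrum. We also prove that the form defined by the Hazewinkel generators is never $E_\infty$ for $n\geq 2$. The construction rests on an algebraization theorem for ordinary Frobenius lifts, and it provides localization sequences in logarithmic topological Hochschild homology for Johnson--Wilson theories of all heights.
\end{abstract}

\maketitle

\section{Introduction}
Much of what is known about the topological Hochschild homology and algebraic $K$-theory of complex $K$-theory and its Adams summand depends on their being commutative ring spectra. In particular, the graded units, multiplicative orientations, and logarithmic structures studied by Sagave and Schlichtkrull~\cite{SS19}, and in their work with Rognes~\cite{RSS15}, take a strictly commutative ring spectrum as input, and the resulting localization sequences ask for a periodic one. At chromatic height $n$, the role of the Adams summand is played by the Johnson--Wilson spectrum $E(n)$, whose coefficient ring is
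\[
A_*=\mZ_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}],\qquad |v_i|=2(p^i-1).
\]
It is an old question whether $E(n)$ can be made commutative for $n\geq2$. The purpose of the present paper is to answer it.

The definition of $E(n)$ involves a choice of which generators of $v_n^{-1}\BP_*$ to kill. We write $v_1,v_2,\dots$ for the Hazewinkel generators. By a \emph{form of $E(n)$} we mean a homotopy commutative ring spectrum $E$ with an orientation $\BP\to E$ under which $v_1,\dots,v_n$ define an isomorphism $A_*\cong\pi_*E$. Such a spectrum is Landweber exact, with
\[
E_*(X)=v_n^{-1}\BP_*(X)/(v_{n+1}-f_{n+1},\,v_{n+2}-f_{n+2},\,\dots)
\]
for certain elements $f_m\in A_*$. The \emph{standard form} is the one with all $f_m=0$. Our main result is proved in Section~\ref{sec:realization}.

\begin{theorem}\label{thm:main}
For every prime $p$ and every $n\geq1$, there is an $E_\infty$ ring spectrum which is a form of $E(n)$. Given $N\geq1$, it can be chosen such that all the elements $f_m$ belong to $(p,v_1)^N$.
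\end{theorem}

The standard form can thus be approximated arbitrarily well by commutative ones. The next theorem, proved in Section~\ref{sec:standard}, shows that some perturbation is necessary.

\begin{theorem}\label{thm:standard}
For every prime $p$ and every $n\geq2$, the multiplication on the standard form of $E(n)$ does not refine to an $E_\infty$ structure.
\end{theorem}

Baker and Richter~\cite{BR05} showed that $E(1)$ is $E_\infty$, so we assume from now on that $n\geq2$. They also showed that the $K(n)$-localization of $E(n)$ has a unique $E_\infty$ structure, in analogy with the Goerss--Hopkins--Miller theorem~\cite{GH04}. Lawson~\cite{Law10} combined the theory of displays with a theorem of Lurie to treat the localization at $K(2)\vee\dots\vee K(n)$. Without any completion, commutative forms of $E(2)$ at the primes $2$ and $3$ are obtained from the forms of $\BP\langle2\rangle$ constructed by Lawson--Naumann~\cite{LN12} and Hill--Lawson~\cite{HL10}; these come from modular and Shimura curves. For general $n$ and $p$, the work of Hahn and Wilson~\cite{HW22} gives $E_3$ forms. Commutativity of $E(2)$ at odd primes appears as a hypothesis in the calculations of Ausoni and Richter~\cite{AR20}. Theorem~\ref{thm:main} contrasts with the connective situation, where Lawson~\cite{Law18} and Senger~\cite{Sen17} have shown that $\BP\langle n\rangle$ is not $E_\infty$ for $n\geq4$.

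\subsection{Ordinary Frobenius lifts}
We start from Lawson's $E_\infty$ ring spectrum $\hE$, whose coefficient ring is the $(p,v_1)$-adic completion $\hA_*$ of $A_*$. The problem is to undo the completion at $v_1$. The ring $\pi_0L_{K(1)}\hE$ consists of $p$-adic Laurent series in the variables
\[
y_i=v_i/v_1^{(p^i-1)/(p-1)},\qquad 2\leq i\leq n,
\]
and it carries a power operation $\psi$ that lifts the Frobenius. The main condition for undoing the completion is that the series $\psi(y_i)$ be $p$-adic limits of Laurent polynomials. For $n=2$, this reduction is due to Lawson and Naumann~\cite{LN12}; it follows the pattern of the construction of $\mathit{tmf}$ in~\cite{Beh14}.

The condition fails for the variables $y_i$, and this gives Theorem~\ref{thm:standard}. However, $\psi$ is \emph{ordinary}, which means that its Jacobian matrix is $p$ times an invertible matrix. Our key observation is that, modulo any power of $p$, an ordinary Frobenius lift is determined up to a change of variables by a finite order expansion in $v_1$. This leads to Theorem~\ref{thm:algebraization}, which states that \emph{every} ordinary Frobenius lift becomes algebraic after an arbitrarily small change of variables. No algebraic family of abelian varieties is needed, and hence there is no restriction on $n$ or $p$.

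\subsection{Applications to logarithmic structures}
Theorem~\ref{thm:main} makes the methods of~\cite{RSS15,SS19} available for Johnson--Wilson theories of all heights. If $j\colon e\to E$ is the connective cover of a commutative form of $E(n)$, then the graded units of $E$ define a commutative log structure on $e$. We obtain in Corollary~\ref{cor:log} a homotopy cofiber sequence
\[
\THH(e)\to\THH(e,j_*\GL_1^{\cJ}(E))\to\Sigma\THH(\tau_{<2(p^n-1)}e),
\]
which for $n=1$ is the localization sequence for the Adams summand.

\subsection{Organization}
Section~\ref{sec:complete} reviews the construction of $\hE$, and in Section~\ref{sec:ordinary} we show that its $K(1)$-local power operation is ordinary. The Frobenius lift is algebraized in Section~\ref{sec:algebraization} and the formal group law in Section~\ref{sec:fgl}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:realization} and Theorem~\ref{thm:standard} in Section~\ref{sec:standard}. Section~\ref{sec:log} contains the applications, and Appendix~\ref{app:newton} records a version of the implicit function theorem.

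\section{The completed Johnson--Wilson spectrum}\label{sec:complete}
The material in this section is essentially due to Lawson~\cite{Law10}. We go through it because we shall need the explicit formulas. Throughout the paper, $d_i=(p^i-1)/(p-1)$ and $I=(p,v_1)$. Completions of graded rings are formed degreewise. The following observation will be used several times.

\begin{lemma}\label{lem:strict}
Let $R\subset R'$ be torsion free $\mZ_{(p)}$-algebras such that $R/p\to R'/p$ is injective. If two formal group laws over $R$ are strictly isomorphic over $R'$, then they are strictly isomorphic over $R$.
\end{lemma}
\begin{proof}
The isomorphism is the composite of a logarithm and an exponential, so its coefficients belong to $R[1/p]\cap R'=R$.
\end{proof}

\subsection{The $p$-divisible group}
Let $W=W(\mF_{p^n})$ and consider the rings
\[
O=W[u_1,\dots,u_{n-1}]^{\wedge}_{(p,u_1)}\subset O'=W[[u_1,\dots,u_{n-1}]]
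\]
with the Frobenius lift $\phi(u_i)=u_i^p$. The $u_i$ form a $p$-basis for $O/p$ and for $O'/p$, and modules of differentials are understood to be $p$-completed, so that they are free on the $du_i$. We set $u_n=1$ and let $\Gamma$ be the $p$-typical formal group law over $O$ with $v_i=u_i$ for $i\leq n$ and $v_i=0$ for $i>n$. Its logarithm satisfies Hazewinkel's equation
\begin{equation}\label{eq:log}
\ell(x)=x+\sum_{i=1}^n\frac{u_i}{p}\,\ell^{\phi^i}(x^{p^i}),
\end{equation}
and over $O'$ it is a Lubin--Tate universal deformation.

Let $H$ be the free $O$-module on $e_1,\dots,e_n$, with the $\phi$-linear operator
\begin{equation}\label{eq:F}
Fe_1=pe_2,\qquad Fe_i=e_{i+1}\quad(1<i<n),\qquad Fe_n=e_1-\sum_{i=1}^{n-1}u_ie_{i+1}.
\end{equation}
The associated operator $V=pF^{-1}\colon H\to\phi^*H$ is given modulo $p$ by $Ve_1=u_1e_1$, $Ve_2=e_1$, and $Ve_i=0$ for $i>2$. The group $\Delta=\mF_{p^n}^\times\rtimes\Gal(\mF_{p^n}/\mF_p)$ acts on $(O,H,F)$: the Galois group acts through $W$, and $\zeta\in\mF_{p^n}^\times$ multiplies $u_i$ by $[\zeta]^{1-p^i}$ and $e_i$ by $[\zeta]^{p^{i-1}}$.

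\begin{proposition}\label{prop:G}
There is a $\Delta$-equivariant $p$-divisible group $G$ over $O$, of height $n$ and dimension one, with the following properties.
\begin{enumerate}
\item Its contravariant Dieudonn\'e module is $(H,F)$, with Hodge line $Oe_1$.
\item Its formal completion is $\Gamma$, with $e_1=d\ell$, and $G_{O'}\cong\Gamma[p^\infty]$.
\item Write the Gauss--Manin connection as $\nabla e_1=\sum_j\xi_j\,du_j$. Then
\begin{equation}\label{eq:xi}
\xi_j\equiv e_{j+1}+u_1u_j^{p-1}F\xi_j\pmod p.
\end{equation}
In particular, the Kodaira--Spencer matrix $\kappa$, whose entry $\kappa_{ij}$ is the coefficient of $e_{i+1}$ in $\xi_j$ for $1\leq i,j<n$, is invertible.
\end{enumerate}
\end{proposition}
\begin{proof}
The ring $O/u_1^m$, with the ideal $(p^m)$ and the lift $\phi$, is a frame for $O/(p^m,u_1^m)$. Zink's theorem \cite[Theorem~4]{Zin01} states that, over an excellent ring with a frame, evaluation of the covariant Dieudonn\'e crystal is an equivalence from formal $p$-divisible groups to windows. The triple $(H,Oe_1+p^mH,F)$ reduces to a window, since $\frac1pFe_1,Fe_2,\dots,Fe_n$ is a basis and $V$ is nilpotent modulo $(p,u_1)$. Letting $m$ vary we get a $p$-divisible group over $O$, and we define $G$ to be its Cartier dual. This gives (1).

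The Dieudonn\'e module of $\Gamma[p^\infty]$ over $O'$ is the module of quasi-logarithms modulo integral power series, with $Fg=g^\phi(x^p)$ and with Hodge line spanned by $\ell$; see \cite[Section~5]{Kat81}. The classes $\ell,\frac1pF\ell,\dots,\frac1pF^{n-1}\ell$ form a basis, as can be checked at the closed point, and by \eqref{eq:log} they satisfy the relations \eqref{eq:F}. Hence $G_{O'}\cong\Gamma[p^\infty]$, and (2) follows from Lemma~\ref{lem:strict}.

For (3) we use that $\nabla F=(F\otimes d\phi)\nabla$ and $d\phi(du_j)=pu_j^{p-1}du_j$. This shows that $e_3,\dots,e_n$ and $Fe_n$ are horizontal modulo $p$ and that $\nabla e_2=\sum_ju_j^{p-1}F\xi_j\,du_j$. Applying $\nabla$ to $e_1=\sum_{i<n}u_ie_{i+1}+Fe_n$ we get \eqref{eq:xi}. Thus $\kappa$ is the identity matrix modulo $(p,u_1)$.
\end{proof}

By the deformation theory of $p$-divisible groups \cite[Section~4]{Ill85}, invertibility of $\kappa$ has the following consequence, which we refer to as \emph{versality}. If $R'\to R$ is a nilpotent thickening of rings in which $p$ is nilpotent, then the lifts of a homomorphism $f\colon O\to R$ to $R'$ correspond bijectively to the deformations of $f^*G$ over $R'$.

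\begin{proposition}\label{prop:Ehat}
There is an $E_\infty$ ring spectrum $\hE$ with $\pi_*\hE=\hA_*$ and with the formal group law of the standard form of $E(n)$.
\end{proposition}
\begin{proof}
Lurie \cite[Theorems~3.4.1 and~6.0.3]{Lur18} associates an even weakly periodic $E_\infty$ ring spectrum to every nonstationary one-dimensional $p$-divisible group over an $F$-finite Noetherian $\mF_p$-algebra, functorially in isomorphisms. Its $\pi_0$ is the universal deformation ring, and its formal group is the identity component of the universal deformation. By versality this applies to $G$ over $O/p$, and the universal deformation is $(O,G)$. We get an $E_\infty$ ring spectrum $\widetilde E$ with a $\Delta$-action and $\pi_*\widetilde E=O[u^{\pm1}]$, where $u\in\pi_2$ corresponds to $e_1$. Set $\hE=\widetilde E^{h\Delta}$. The higher cohomology of $\Delta$ vanishes, because $\mF_{p^n}^\times$ has order prime to $p$ and the Galois group acts semilinearly over $W$. The ring of invariants is $\hA_*$, with $v_i=u_iu^{p^i-1}$. The formal group law is identified by Proposition~\ref{prop:G}(2) and Lemma~\ref{lem:strict}.
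\end{proof}

\section{The $K(1)$-local power operation}\label{sec:ordinary}
The ring $\pi_0$ of a $K(1)$-local $E_\infty$ ring spectrum carries natural operations $\psi$ and $\delta$, where $\psi$ is a ring homomorphism and $\psi(x)=x^p+p\delta(x)$; see \cite{Hop14}, where $\delta$ is denoted by $\theta$. In this section we analyze these operations for $\hL=L_{K(1)}\hE$. We have
\[
\pi_*\hL=\hA_*[v_1^{-1}]^\wedge_p,
\]
and we write $\hB=\pi_0\hL$. The elements $y_i=v_i/v_1^{d_i}$, for $2\leq i\leq n$, form a $p$-basis for $\hB/p$. The following terminology is taken from Mochizuki~\cite{Moc96}.

\begin{definition}
A Frobenius lift $\psi$ on $\hB$ is \emph{ordinary} if the matrix $\frac1p(\partial\psi(y_i)/\partial y_j)$ is invertible.
\end{definition}

This condition does not depend on the choice of $p$-basis. The ring $S=O[u_1^{-1}]^\wedge_p=\pi_0L_{K(1)}\widetilde E$ is finite \'etale over $\hB$, since $u_1^{d_n}=y_n^{-1}$ and $u_i=y_iu_1^{d_i}$. We may therefore test the condition on $S$, using the matrix $J_u=\frac1p(\partial\psi(u_i)/\partial u_j)$.

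\begin{proposition}\label{prop:ordinary}
The power operation $\psi$ on $\hB$ is ordinary. More precisely,
\[
\det J_u\equiv\pm\,u_1^{-n}(\det\kappa)^{1-p}\pmod p.
\]
\end{proposition}
\begin{proof}
Over $S$, the group $G$ has a unique connected subgroup $C$ of order $p$, and $C$ lifts the kernel of Frobenius. By versality, there is a unique Frobenius lift $\psi'$ on $S$ together with an isomorphism $\psi'^*G\cong G/C$ that lifts the canonical one modulo $p$.

We claim that $\psi'=\psi$. The localization $E_n=L_{K(n)}\widetilde E$ is the Lubin--Tate spectrum with $\pi_0E_n=O'$. The map $S\to S'=\pi_0L_{K(1)}E_n$ is injective and commutes with $\psi$. By \cite{Str98} and \cite[Section~12]{AHS04}, the quotient of $E_n^0(B\Sigma_p)$ by the transfer ideal classifies subgroups of order $p$ in $\Gamma$, and the total power operation classifies the quotient of $\Gamma$ by the universal subgroup. The corresponding quotient for $L_{K(1)}E_n$ is $S'$, and there the total power operation is $\psi$. The subgroup classified by the map from the first quotient to $S'$ lies in the formal group of $L_{K(1)}E_n$, so it equals $C$. Hence $\psi$ and $\psi'$ define two maps $O\to S'$ which lift the Frobenius and classify the same deformation $G/C$. They agree by versality, and the claim follows.

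We thus have an isogeny $\pi\colon G\to\psi^*G$ over $S$ that lifts the Frobenius, and an isogeny $\pi'\colon\psi^*G\to G$ with $\pi'\pi=p$ that lifts the Verschiebung. These induce horizontal maps of Dieudonn\'e modules which preserve the Hodge lines. We have $\pi'^*e_1=a\,\psi^*e_1$ with $a\equiv u_1$ modulo $p$, and therefore $\pi^*\psi^*e_1=pa^{-1}e_1$. Let $U$ be the matrix of the map induced by $\pi^*$ on the quotient by the Hodge line. Modulo $p$ it is the matrix of $F$, so $\det U\equiv\pm u_1$ by \eqref{eq:F}. Applying $\nabla$ to $\pi^*\psi^*e_1$ and reducing modulo $e_1$, we get
\[
pa^{-1}\kappa=U\cdot\psi(\kappa)\cdot pJ_u.
\]
The result follows by cancelling $p$ and taking determinants.
\end{proof}

\section{Algebraization of ordinary Frobenius lifts}\label{sec:algebraization}
This section is purely algebraic. We let $\psi$ be any ordinary Frobenius lift on $\hB$ and define $\delta$ by $\psi(x)=x^p+p\delta(x)$. It satisfies
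\begin{equation}\label{eq:delta}
\delta(x+h)=\delta(x)+\delta(h)-\sum_{j=1}^{p-1}\frac1p\binom pj x^{p-j}h^j.
\end{equation}

\subsection{Coordinate systems}
Consider the monomials $y^\beta=y_2^{\beta_2}\cdots y_n^{\beta_n}$, where $\beta_i\geq0$ for $i<n$ and $\beta_n\in\mZ$. The \emph{order} of $y^\beta$ is its exponent of $v_1$, that is, $-\sum_i\beta_id_i$. An element of $\hB/p^k$ is a formal linear combination of these monomials in which only finitely many terms have order below any given bound. We write $\nu$ for the least order that occurs, and for a vector or matrix we take the minimum over the entries. The ring $\hB/p^k$ is complete with respect to $\nu$, and the Laurent polynomials are dense in it. The subring $\hA_0\subset\hB$ is defined by the condition that only monomials of non-negative order occur, so $\nu$ is also defined on $\hA_0$.

A \emph{coordinate system} is a vector $z=(z_2,\dots,z_n)$ such that $z-y$ has entries in $\hA_0$ and positive order. Substitution of $z$ for $y$ is then an order preserving automorphism $P\mapsto P(z)$ of each of the rings $\hB/p^k$. The divided derivatives $\partial^{[\alpha]}$ do not decrease the order, and for $f$ of positive order we have Taylor's formula
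\[
P(z+f)=\sum_\alpha(\partial^{[\alpha]}P)(z)f^\alpha.
\]
The entries of a coordinate system again form a $p$-basis for $\hB/p$.

\begin{lemma}\label{lem:estimate}
For each $k$ there is a constant $c$ such that, for all $h\in\hA_0$, the image of $\delta(h)$ in $\hB/p^k$ has order at least $p\nu(h)-c$.
\end{lemma}
\begin{proof}
We have $\psi(h)=\sum_\alpha(\partial^{[\alpha]}h)(y^p)\,(p\delta(y))^\alpha$, since both sides define Frobenius lifts and these agree on a $p$-basis. Modulo $p^{k+1}$ only the terms with $|\alpha|\leq k$ remain, and $(\partial^{[\alpha]}h)(y^p)$ has order at least $p\nu(h)$. The same bound holds for $h^p$, which gives the result.
\end{proof}

The next proposition is the finite determinacy statement from the introduction.

\begin{proposition}\label{prop:determinacy}
Let $z$ be a coordinate system and write $\delta(z)=D(z)$. Given $k,N\geq1$, there is an integer $M$ with the following property. If $P\in(\hB/p^k)^{n-1}$ satisfies $\nu(P-D)\geq M$, then there is an $f\in\hA_0^{\,n-1}$ with $\nu(f)\geq N$ such that
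\[
\delta(z+f)\equiv P(z+f)\pmod{p^k}.
\]
\end{proposition}
\begin{proof}
Write $D'$ and $P'$ for the Jacobian matrices. The matrix
\[
J=\diag(z_i^{p-1})+D'(z)=\tfrac1p(\partial\psi(z_i)/\partial z_j)
\]
is invertible because $\psi$ is ordinary. By \eqref{eq:delta} and Taylor's formula, the congruence to be solved is the equation $f=\Phi(f)$ in $(\hB/p^k)^{n-1}$, where
\[
\Phi(f)=J^{-1}\big((D-P)(z)+(D'-P')(z)f+\delta(f)+Q(f)\big).
\]
Here $Q$ is a power series in $f$ without terms of degree less than two. Its coefficients are integer multiples of the $z_i^j$ with $j<p$ and of divided derivatives of $P$.

Choose $c\geq0$ such that Lemma~\ref{lem:estimate} holds and such that $J^{-1}$, $D$, and the $z_i^j$ with $j<p$ have order at least $-c$ modulo $p^k$. We may assume that $N>2c$, and we set $M=N+c$. Then the coefficients of $Q$ have order at least $-c$.

The value of $\delta(f)$ modulo $p^k$ depends on more than the class of $f$ modulo $p^k$, so we fix representatives. Let $\mathcal B$ be the set of vectors in $\hA_0^{\,n-1}$ of order at least $N$ in which the coefficient of every monomial $y^\beta$ belongs to $\{0,\dots,p^k-1\}$. Reduction modulo $p^k$ identifies $\mathcal B$ isometrically with the complete metric space of vectors of order at least $N$ in $(\hB/p^k)^{n-1}$.

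Suppose that $f,g\in\mathcal B$ and $\nu(f-g)=r\geq N$. By \eqref{eq:delta} and Lemma~\ref{lem:estimate}, the order of $\delta(f)-\delta(g)$ modulo $p^k$ is at least
\[
\min(pr-c,\,r+N)\geq r+N-c.
\]
The terms $Q(f)-Q(g)$ and $(D'-P')(z)(f-g)$ also have order at least $r+N-c$. Hence
\[
\nu(\Phi(f)-\Phi(g))\geq r+N-2c>r.
\]
Since also $\nu(\Phi(0))\geq M-c=N$, the map $\Phi$ defines a contraction of $\mathcal B$. Its fixed point is the required solution.
\end{proof}

\begin{theorem}\label{thm:algebraization}
Let $\psi$ be an ordinary Frobenius lift on $\hB$ and let $N\geq1$. There is a coordinate system $z$ with $\nu(z-y)\geq N$ such that the subring
\[
B_z=\mZ[z_2,\dots,z_{n-1},z_n^{\pm1}]^\wedge_p\subset\hB
\]
is closed under $\delta$.
\end{theorem}
\begin{proof}
We construct coordinate systems $z^{(k)}$ and vectors $P_k$ with entries in the ring $\mZ[y_2,\dots,y_{n-1},y_n^{\pm1}]$ such that
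\[
\delta(z^{(k)})\equiv P_k(z^{(k)}),\qquad P_{k+1}\equiv P_k\pmod{p^k},
\]
and $\nu(z^{(k+1)}-z^{(k)})\geq N+k$. Start with $z^{(0)}=y$ and $P_0=0$. Given $z^{(k)}$, write $\delta(z^{(k)})=D(z^{(k)})$, so that $D=P_k+p^kh$ for some $h$. Truncating $h$ modulo $p$ at a high order, we get a Laurent polynomial $P_{k+1}\equiv P_k$ modulo $p^k$ which is as close to $D$ in $\hB/p^{k+1}$ as we like. Proposition~\ref{prop:determinacy} then provides $z^{(k+1)}$.

The $z^{(k)}$ converge with respect to $\nu$ to a coordinate system $z$, and the $P_k$ converge $p$-adically to a vector $P$ with entries in $B_y$. For $j\geq k$ we have $\delta(z^{(j)})\equiv P_k(z^{(j)})$ modulo $p^k$. By \eqref{eq:delta} and Lemma~\ref{lem:estimate}, we may pass to the limit over $j$ in this congruence. Hence $\delta(z)=P(z)$ has entries in $B_z$. It follows that $\psi$ preserves $B_z$, and so does $\delta$ because $B_z/p\to\hB/p$ is injective.
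\end{proof}

\section{Algebraization of the formal group law}\label{sec:fgl}
We next adapt the formal group law of $\hE$ to the new coordinates. For a graded $p$-typical formal group law over $\hA_*$, we write $w_i\in\hA_*$ for the images of the Hazewinkel generators. In the laws that we consider, $w_1$ is a unit multiple of $v_1$, so the ratios $w_i/w_1^{d_i}$ are elements of $\hB$.

\begin{lemma}\label{lem:perturb}
Fix such a formal group law and integers $m\geq2$ and $N\geq1$. There is an integer $M$ with the following property. Given $\epsilon_i\in I^M$ of degree $|v_i|$ for $2\leq i\leq m$, there is a strict isomorphism, congruent to the identity modulo $I^N$, to a $p$-typical law whose generators satisfy $w_1'\in(1+I^N)w_1$ and
\[
w_i'/(w_1')^{d_i}=(w_i+\epsilon_i)/w_1^{d_i},\qquad 2\leq i\leq m.
\]
\end{lemma}
\begin{proof}
The strict isomorphism with parameters $t_1,\dots,t_m$, and with $t_j=0$ for $j>m$, changes $w_i$ into $w_i'=\eta_R(v_i)(w,t)$, where $\eta_R$ is the right unit of $\BP_*\BP$. Set $\epsilon_1=0$. It suffices to solve the equations
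\[
(1+t_0)^{d_i}\,\eta_R(v_i)(w,t)-w_i=\epsilon_i,\qquad1\leq i\leq m,
\]
with $t_0,\dots,t_m\in I^N$, where $t_0$ has degree zero.

The $i$th equation only involves $t_0,\dots,t_i$. The coefficient of $t_i$ in it is $p$, and the coefficient of $t_0$ in the first equation is $w_1$. For $i\geq2$, the coefficient of $t_{i-1}$ is congruent to $-w_1^{p^{i-1}}$ modulo $p$. These facts follow from the formulas
\[
v_i=p\ell_i-\sum_{0<j<i}\ell_jv_{i-j}^{p^j},\qquad\eta_R(\ell_i)=\sum_{0\leq j\leq i}\ell_jt_{i-j}^{p^j}
\]
of \cite[Appendix~2]{Rav86}, in which $\ell_0$ and $t_0$ are to be read as $1$. Thus, in the Jacobian matrix at the origin, the minor that omits $t_0$ is $p^m$, and the minor that omits $t_m$ is a power of $w_1$ up to sign and modulo $p$. These two minors generate an ideal containing a power of $I$, and Lemma~\ref{lem:newton} applies.
\end{proof}

\begin{proposition}\label{prop:subring}
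For every $N\geq2$, there is a $p$-typical orientation of $\hE$ whose generators $w_i$ have the following properties.
\begin{enumerate}
\item We have $w_i\equiv v_i$ modulo $I^N$ for $i\leq n$ and $w_i\in I^N$ for $i>n$. Moreover, $w_1$ is a unit multiple of $v_1$.
\item All the $w_i$ belong to the subring $A'_*=\mZ_{(p)}[w_1,\dots,w_{n-1},w_n^{\pm1}]$ of $\hA_*$.
\item The degree zero part of $A'_*[w_1^{-1}]^\wedge_p$ is closed under the power operation $\delta$ on $\hB$.
\end{enumerate}
\end{proposition}

By (1), the substitution $v_i\mapsto w_i$ for $i\leq n$ is an automorphism of $\hA_*$. In particular, $A'_*$ is isomorphic to $A_*$, and $\hA_*$ is its $(p,w_1)$-adic completion.

\begin{proof}
Apply Lemma~\ref{lem:perturb} to the standard formal group law with $m=n$, and let $M$ be the resulting integer. Proposition~\ref{prop:ordinary} and Theorem~\ref{thm:algebraization} give a coordinate system $z$ with $\nu(z-y)\geq M$ such that $B_z$ is closed under $\delta$. Taking $\epsilon_i=v_1^{d_i}z_i-v_i$, we obtain a law which satisfies (1) and
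\begin{equation}\label{eq:low}
w_i=w_1^{d_i}z_i,\qquad2\leq i\leq n.
\end{equation}

We now treat $m=n+1,n+2,\dots$ in turn. At stage $m$ we apply Lemma~\ref{lem:perturb} to the current law, with $N+m$ in place of $N$ and with $\epsilon_i=0$ for $i<m$. Since $\mZ_{(p)}[w_1,\dots,w_n^{\pm1}]$ is dense in $\hA_*$, we can choose $\epsilon_m$ so that $w_m+\epsilon_m$ belongs to this subring. By \eqref{eq:low}, this means that $w_m+\epsilon_m=w_1^{d_m}Q_m(z)$ for a Laurent polynomial $Q_m$ over $\mZ_{(p)}$ of order at least $-d_m$. The new law satisfies \eqref{eq:low} and
\begin{equation}\label{eq:high}
w_i=w_1^{d_i}Q_i(z),\qquad n<i\leq m.
\end{equation}
The composites of these strict isomorphisms converge $I$-adically. The limit defines an orientation satisfying (1), \eqref{eq:low}, and \eqref{eq:high} for all $m$. This gives (2), and the ring in (3) is $B_z$.
\end{proof}

\section{Realization by commutative ring spectra}\label{sec:realization}
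Fix an orientation as in Proposition~\ref{prop:subring}. We write $\cA_*=A'_*[w_1^{-1}]^\wedge_p$, so that $\cA_0=B_z$. In this section we first realize the inclusion $\cA_*\subset\pi_*\hL$ by a map of $E_\infty$ ring spectra, and then glue the result to $\hE$.

\subsection{The $K(1)$-local part}
Let $K$ be $p$-complete complex $K$-theory. In Lemma~\ref{lem:cells} and Proposition~\ref{prop:Eord}, all constructions take place in the $K(1)$-local category. The first step uses the method of attaching $E_\infty$ cells from~\cite{Hop14}.

\begin{lemma}\label{lem:cells}
There is a $K(1)$-local $E_\infty$ ring spectrum $R$ with an $E_\infty$ map $R\to\hL$ such that $\pi_*(K\wedge R)=K_*\otimes B_z$. The Adams operations act trivially on $B_z$, and the map $B_z\to\pi_0(K\wedge\hL)$ is the restriction of the Hurewicz map on $\hB$.
\end{lemma}
\begin{proof}
Let $T$ be obtained from the free $E_\infty$ ring spectrum on classes $z_2,\dots,z_n$ of degree zero by inverting $z_n$. By McClure's theorem (see \cite{Hop14}), $\pi_*(K\wedge T)$ is the $p$-completion of $K_*[\delta^jz_i\mid j\geq0][z_n^{-1}]$. Since $\pi_0T$ is derived $p$-complete, the $z_i$ define a ring homomorphism $B_z\to\pi_0T$. In $\hB$ we have relations $\delta(z_i)=P_i(z)$ with $P_i(z)\in B_z$, and we set
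\[
\rho_i=\delta(z_i)-P_i(z)\in\pi_0T.
\]
Let $T'$ be the free $E_\infty$ ring spectrum on classes $\rho_2,\dots,\rho_n$, augmented over the sphere spectrum by $\rho_i\mapsto0$, and define $R=T\wedge_{T'}\mS$. The evident map $T\to\hL$ takes the $\rho_i$ to zero, so it extends over $R$.

It follows inductively from \eqref{eq:delta} that $\delta^j\rho_i-\delta^{j+1}z_i$ belongs to the $p$-complete subring of $\pi_0(K\wedge T)$ generated by $B_z$ and the $\delta^lz_s$ with $l\leq j$. Therefore $\pi_0(K\wedge T)$ is the $p$-completed polynomial ring over $B_z$ on the elements $\delta^j\rho_i$. The K\"unneth spectral sequence now gives $\pi_*(K\wedge R)=K_*\otimes B_z$. The remaining statements hold because the $z_i$ come from $\pi_0R$.
\end{proof}

\begin{proposition}\label{prop:Eord}
There is a map of $E_\infty$ ring spectra $E^{\ord}\to\hL$ which on homotopy groups is the inclusion $\cA_*\subset\pi_*\hL$.
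\end{proposition}
\begin{proof}
Let $\Pi\subset\mZ_p^\times$ be the discrete subgroup generated by the roots of unity together with $1+p$ if $p$ is odd, and with $5$ if $p=2$. It acts on $K$ by $E_\infty$ maps \cite{GH04}, and $\hL\simeq(K\wedge\hL)^{h\Pi}$.

By Proposition~\ref{prop:subring}(2), the formal group law of $\hE$ is defined over $A'_*$. We may thus form the ring
\[
\cV_*=\big(K_*\otimes_{\MU_*}\MU_*\MU\otimes_{\MU_*}A'_*\big)^\wedge_p.
\]
By Landweber exactness, it maps $\Pi$-equivariantly to $\pi_*(K\wedge\hL)$. It classifies isomorphisms from a formal group of height one to the multiplicative group. By Lazard's theorem \cite[Appendix~2]{Rav86}, it is therefore the $p$-completion of a tower of Galois extensions of the graded ring $\cA_*$, with Galois group $\mZ_p^\times$. This has two consequences. First, $H^*(\Pi;\cV_*)$ is $\cA_*$, concentrated in cohomological degree zero. Second, $\cV_*=K_*\otimes\cV_0$, where $\cV_0$ is the $p$-completion of a union of $\Pi$-stable finite \'etale $B_z$-algebras.

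An \'etale algebra over $\pi_0$ of an $E_\infty$ ring spectrum lifts functorially to an $E_\infty$ algebra, and the space of algebra maps out of the lift is the set of algebra maps on $\pi_0$; see \cite[Theorem~7.5.0.6 and Corollary~7.5.4.6]{Lur17}. We apply this to the $\Pi$-equivariant map $K\wedge R\to K\wedge\hL$ from Lemma~\ref{lem:cells} and to the finite \'etale algebras above. Passing to the colimit, we get a $\Pi$-equivariant factorization
\[
K\wedge R\to R'\to K\wedge\hL
\]
through an $E_\infty$ ring spectrum with $\pi_*R'=\cV_*$. Set $E^{\ord}=(R')^{h\Pi}$. The homotopy fixed point spectral sequence shows that $\pi_*E^{\ord}=\cA_*$. The induced map to $\pi_*\hL$ is the inclusion, as can be checked after composing with the injection $\pi_*\hL\to\pi_*(K\wedge\hL)$.
\end{proof}

\subsection{Gluing}
We can now complete the construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
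We may assume that $N\geq2$. Let $E_p$ be the pullback of the diagram of $E_\infty$ ring spectra $\hE\to\hL\leftarrow E^{\ord}$. The sequence
\[
0\to(A'_*)^\wedge_p\to\hA_*\oplus\cA_*\to\pi_*\hL\to0
\]
is exact modulo $p$, because $\hA_*/p$ is the $w_1$-adic completion of $A'_*/p$. Its terms are $p$-complete and torsion free, so it is exact. Hence $\pi_*E_p=(A'_*)^\wedge_p$.

Next let $E_\mQ$ be obtained from the free $E_\infty$ $H\mQ$-algebra on classes $w_1,\dots,w_n$ by inverting $w_n$. Then $\pi_*E_\mQ=A'_*\otimes\mQ$, and there is an $E_\infty$ map $E_\mQ\to E_p\wedge H\mQ$ that induces the inclusion on homotopy groups. Define $E$ to be the pullback of
\[
E_p\to E_p\wedge H\mQ\leftarrow E_\mQ.
\]
The ring $A'_*$ is a free $\mZ_{(p)}$-module in each degree, so the Mayer--Vietoris sequence gives $\pi_*E=A'_*$.

Being even, $E$ admits a complex orientation. Over $\hA_*$, its formal group law is strictly isomorphic to the law with generators $w_i$. By Lemma~\ref{lem:strict}, the two laws are strictly isomorphic over $A'_*$. Thus $E$ has a $p$-typical orientation that takes $v_i$ to $w_i$ for all $i$, and $E$ is a form of $E(n)$. Finally, for $m>n$ we have $w_m\in I^N\cap A'_*=(p,w_1)^NA'_*$.
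\end{proof}

\section{The standard form}\label{sec:standard}
In this section we show that the change of coordinates in Theorem~\ref{thm:algebraization} cannot be omitted. The obstruction is already visible in the determinant from Proposition~\ref{prop:ordinary}.

\begin{lemma}\label{lem:kappa}
Let $c\in\mF_{p^n}[[u_1]]$ be the reduction of $\det\kappa$ modulo $(p,u_2,\dots,u_{n-1})$. Then $c^{1-p}$ is not a polynomial.
\end{lemma}
\begin{proof}
Modulo this ideal, \eqref{eq:xi} gives $\xi_j=e_{j+1}$ for $j\geq2$ and $\xi_1=e_2+u_1^pF\xi_1$. Write $\xi_1=\sum_ic_ie_i$, so that $c=c_2$. By \eqref{eq:F} we have
\[
c_2=1-u_1^{p+1}c_n^p,\qquad c_{i+1}=u_1^pc_i^p\quad(2\leq i<n).
\]
Setting $r=p^{n-1}$ and eliminating $c_3,\dots,c_n$, we get $c=1-u_1^{d_n}c^r$.

Suppose that $c^{1-p}$ is a polynomial. Since $p-1$ divides $r-1$, the element $h=c^{-1}=1+u_1^{d_n}c^{r-1}$ is then a rational function. It is in fact a polynomial, because $h^{p-1}$ is one. It satisfies $h^r-h^{r-1}=u_1^{d_n}$, so $d_n=r\deg h$. This is impossible, since $d_n$ is prime to $p$.
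\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
Suppose that the standard form $E(n)$ is $E_\infty$. The multiplication on $L_{K(n)}E(n)$ has a unique $E_\infty$ refinement \cite{BR05}. Hence there is an $E_\infty$ equivalence $L_{K(n)}E(n)\simeq L_{K(n)}\hE$ which is the identity on homotopy groups. Inside the ring $\pi_0L_{K(1)}L_{K(n)}\hE$, it follows that the subring $\pi_0L_{K(1)}E(n)=B_y$ of $\hB$ is preserved by $\psi$. The matrix $\frac1p(\partial\psi(y_i)/\partial y_j)$ therefore has entries in $B_y$.

We have $y_i=u_iu_1^{-d_i}$, and the Jacobian determinant of this change of variables is a unit multiple of a power of $u_1$. Consequently, $\det J_u$ reduces modulo $p$ to an element of $\mF_p[u_1^{\pm1},u_2,\dots,u_{n-1}]$. By Proposition~\ref{prop:ordinary}, the power series $c^{1-p}$ is then a polynomial, which contradicts Lemma~\ref{lem:kappa}.
\end{proof}

\section{Applications to logarithmic structures}\label{sec:log}
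Let $E$ be a form of $E(n)$ as in Theorem~\ref{thm:main}. We may represent it by a positive fibrant commutative orthogonal ring spectrum, or by a commutative symmetric one. The graded units $\GL_1^{\cW}(E)$ of \cite[Section~4]{SS19} and their symmetric analogue $\GL_1^{\cJ}(E)$ are then defined. Every homogeneous unit of $\pi_*E$ is a scalar multiple of a power of $v_n$, so the periodicity degree of $\GL_1^{\cW}(E)$ is $2(p^n-1)$. In particular, the multiplicative graded Thom isomorphism of \cite[Section~7]{SS19} is available with coefficients in $E$.

The connective cover $j\colon e\to E$ carries the direct image log structure $j_*\GL_1^{\cJ}(E)$. Rognes, Sagave, and Schlichtkrull~\cite{RSS15} prove that if $d$ is the least positive degree of a unit in the homotopy of a commutative ring spectrum, then the homotopy cofiber of the map from $\THH$ to log $\THH$ of its connective cover is the suspension of $\THH$ of the Postnikov section in degrees less than $d$. In the present situation this reads as follows.

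\begin{corollary}\label{cor:log}
For every prime $p$ and every $n\geq1$, there is a form $E$ of $E(n)$ whose connective cover is a commutative log ring spectrum with a homotopy cofiber sequence of $\THH(e)$-modules
\[
\THH(e)\to\THH(e,j_*\GL_1^{\cJ}(E))\to\Sigma\THH(\tau_{<2(p^n-1)}e).\eqno\qed
\]
\end{corollary}

Here $E=e[v_n^{-1}]$, and the Postnikov section has homotopy ring $\pi_*(e)/v_n$. For $n\geq2$, the spectrum $e$ is not a form of $\BP\langle n\rangle$, since $\pi_0e$ has relative dimension $n-1$ over $\mZ_{(p)}$. The corollary thus complements the localization sequences for $\BP\langle n\rangle$ in~\cite{RSS25}, which are based on $E_2$ pre-log structures.

\appendix
\section{An implicit function theorem}\label{app:newton}
The following lemma is a graded version of Tougeron's implicit function theorem~\cite{Tou68}. It was used in the proof of Lemma~\ref{lem:perturb}.

\begin{lemma}\label{lem:newton}
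Let $R_*$ be a graded commutative ring which is complete with respect to a homogeneous ideal $I$. Let $g=(g_1,\dots,g_m)$ be homogeneous polynomials without constant terms in finitely many graded variables. Suppose that the $m\times m$ minors of the Jacobian matrix $J$ of $g$ at the origin generate an ideal containing $I^c$. Then for every $N$ there is an $M$ such that the equation $g(t)=\epsilon$ has a homogeneous solution with entries in $I^N$ whenever each $\epsilon_i$ belongs to $I^M$ and has the degree of $g_i$.
\end{lemma}
\begin{proof}
We may assume that $N>c$, and we set $M=N+c$. By Cramer's rule, every vector with entries in $I^r$, where $r\geq c$, has the form $Js$ for a vector $s$ with entries in $I^{r-c}$. Suppose that $t$ has entries in $I^N$ and that $\epsilon-g(t)$ has entries in $I^r$ for some $r\geq M$. Choose a homogeneous $s$ as above with $Js=\epsilon-g(t)$. Then $\epsilon-g(t+s)$ has entries in $I^{r-c+N}\subset I^{r+1}$. Starting from $t=0$, this process converges to a solution.
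\end{proof}

\end{document}
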